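# Kotani theory for nonlinear circle maps and the completeness of devil's staircases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the dynamics at almost every parameter in a monotone family of circle maps driven by an arbitrary ergodic system. For $C^1$ families, the system is either Morse–Smale in a measurable sense or has a unique invariant measure, with square-integrable density. For families $f+\omega$, we use Arnold's complex rotation number to show that the second case is absolutely continuously conjugate to rotations. This case can have positive measure only if the maps are symmetric and the forcing is deterministic. In particular, for every circle homeomorphism $f$ that is not symmetric, $f+\omega$ has rational rotation number for almost every $\omega$. It follows that almost every piecewise affine circle homeomorphism, with any number of breaks, is Morse–Smale.

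## 1. Introduction

In a family of circle maps, which parameters are mode-locked and which are linearizable? For an analytic diffeomorphism $f$, Buff and Goncharuk [BG] showed that Arnold's complex rotation number detects hyperbolicity: its boundary value at $\omega$ is non-real exactly when $f+\omega$ is hyperbolic. We answer the question for almost every parameter, with little or no smoothness, with no arithmetic, and under arbitrary ergodic forcing.

### 1.1 Setting

Let $\mathbb T=\mathbb R/\mathbb Z$. Let $\mathcal H$ be the set of increasing homeomorphisms of $\mathbb R$ commuting with $t\mapsto t+1$, with the uniform distance. Let $T$ be an invertible ergodic transformation of a standard probability space $(X,\mu)$. The unforced case is $X=\{\text{point}\}$. We write $\mathbb E$ for integration over $X$, and $\|\cdot\|$ for the norm of $L^2(X\times\mathbb T)$.

A family $F_{\omega,x}\in\mathcal H$, measurable in $x$, defines skew products
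$$\Phi_\omega(x,t)=(Tx,\;F_{\omega,x}(t)\bmod 1),$$
with fibre iterates $F^n_{\omega,x}$. We consider two kinds of families.

* **Monotone $C^1$ families.** Here $\omega$ ranges over a compact interval, and the maps $(\omega,t)\mapsto F_{\omega,x}(t)$ lie in a $C^1$-compact set of maps with $\partial_tF>0$ and $\partial_\omega F>0$.
* **Arnold families.** Here $F_{\omega,x}=F_x+\omega$ with $\omega\in\mathbb R$, and the $F_x$ lie in a compact subset of $\mathcal H$. No differentiability is assumed.

An *invariant measure* always means a $\Phi_\omega$-invariant probability $m$ with marginal $\mu$. Such measures exist [Ar, Theorem 1.5.10]. We call $m$ *diffuse* if almost all its fibre measures $m_x$ have no atoms. The rotation number
$$\rho(\omega)=\lim_{n\to\infty}\frac{F^n_{\omega,x}(t)-t}{n}=\int (F_{\omega,x}(t)-t)\,dm$$
exists for almost every $x$, and is independent of $x$, $t$ and $m$. It is nondecreasing, hence differentiable almost everywhere. Put
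$$v_{\omega,x}=(\partial_\omega F_{\omega,T^{-1}x})\circ F_{\omega,T^{-1}x}^{-1},$$
so that $v\equiv1$ in an Arnold family.

### 1.2 Results

**Theorem 1 (dichotomy).** *In a monotone $C^1$ family, for almost every $\omega$ exactly one of the following holds.*

**(MS)** *There are invariant families of finite nonempty sets $A_x,R_x\subset\mathbb T$, defined for almost every $x$, which are disjoint and interlaced. The fibre Lyapunov exponent is negative on $A_x$ and positive on $R_x$. Every orbit starting outside $R_x$ approaches the orbit of a point of $A_x$ exponentially fast. All invariant measures are carried by the sets $A_x\cup R_x$.*

**(AC)** *There is exactly one invariant measure. It has a density $p\in L^2(X\times\mathbb T)$, and*
$$\rho'(\omega)=\mathbb E\int_0^1 v_{\omega,x}\,p_x^2\,dt .$$

For an Arnold family, let $Z$ be the set of $\omega$ for which there is a diffuse invariant measure. This set is analytic, hence Lebesgue measurable. In the unforced case it contains all parameters with irrational rotation number. When Theorem 1 applies, $Z$ is the set of (AC) parameters, up to a null set.

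**Theorem 2 (linearization).** *In an Arnold family, for almost every $\omega\in Z$, property (AC) holds and $\log p\in L^1(X\times\mathbb T)$. Consequently $h_x(t)=\int_0^tp_x$ is an absolutely continuous homeomorphism with absolutely continuous inverse, and $h_{Tx}\circ(F_x+\omega)\circ h_x^{-1}$ is a translation, for almost every $x$.*

A map $F\in\mathcal H$ is *symmetric* if
$$\frac{F(t+s)-F(t)}{F(t)-F(t-s)}\longrightarrow1\qquad\text{as } s\to0,\text{ uniformly in }t .$$

**Theorem 3 (complete staircases).** *In an Arnold family, if $Z$ has positive measure, then almost every $F_x$ is symmetric.*

**Corollary A.** *Let $f$ be any orientation-preserving circle homeomorphism, and let $I(f)$ be the set of $\omega$ such that $f+\omega$ has irrational rotation number.*

1. *For almost every $\omega\in I(f)$, the map $f+\omega$ is conjugate to a rotation by a homeomorphism in $W^{1,2}$ with absolutely continuous inverse. In particular, Denjoy counterexamples occur only for a null set of $\omega$.*
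2. *If $f$ is not symmetric, then $I(f)$ is null. This applies if $f$ has a break (a point with unequal one-sided derivatives). It also applies if $f(c+s)-f(c)=O(|s|^{1+\alpha})$ for some $c$ and some $\alpha>0$.*
3. *If $f$ is $C^3$, then $I(f)$ has positive measure if and only if $f$ is a diffeomorphism.*
4. *If $f$ is piecewise affine and is not a rotation, then $f+\omega$ is Morse–Smale for almost every $\omega$. Hence, for each $d\ge2$, almost every piecewise affine circle homeomorphism with $d$ breaks is Morse–Smale.*

The last two theorems concern Arnold families in which all $F_x$ are $L$-bi-Lipschitz. Let $\Omega\subset\mathcal H^{\mathbb Z}$ be the support of the law of $(F_{T^nx})_{n\in\mathbb Z}$.

**Theorem 4 (determinism).** *Suppose $Z$ has positive measure. If $(F_n),(G_n)\in\Omega$ agree for all $n<0$, then $F_0-G_0$ is constant.*

**Corollary B.** *Let the $F_x$ lie in a $C^1$-compact set of diffeomorphisms. Then $F_x+\omega$ satisfies (MS) for almost every $\omega$ in each of the following cases.*

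1. *The derivative $F_x'$ is not almost surely a measurable function of $(F_{T^nx})_{n<0}$.*
2. *The map $x\mapsto F_x$ takes finitely many values, no two differing by a constant, and the sequence $(F_{T^nx})_n$ is almost surely not periodic.*

The second case includes Sturmian and Thue–Morse switching.

In Section 4 we define a holomorphic self-map $\tau$ of the upper half-plane $\mathbb H$. In the unforced case it is Arnold's complex rotation number.

**Theorem 5 (bubbles).** *For every real $\omega$ and $0<\varepsilon\le1/3$,*
$$|\tau(\omega+i\varepsilon)-\rho(\omega)|^2\le18L\operatorname{Im}\tau(\omega+i\varepsilon).$$
*For almost every $\omega$, the boundary value $\tau(\omega+i0)$ is real if and only if $\omega\in Z$, and in that case $\tau(\omega+i\varepsilon)=\rho(\omega)+i\varepsilon\rho'(\omega)+o(\varepsilon)$.*

### 1.3 Previous results and what is new

*Unforced diffeomorphisms.* Herman [H1] proved that $I(f)$ has positive measure for $C^3$ diffeomorphisms. For $C^{2+\alpha}$ diffeomorphisms, Corollary A(1) is known, with a $C^1$ conjugacy. It follows from Tsujii's theorem [Ts] and Herman–Yoccoz theory [H2, Y, KT]. That route needs Denjoy's distortion estimates and continued fractions.

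*Maps with singularities.* That $I(f)$ is null was proved by Świątek [Sw] for smooth maps with non-flat critical points. Khanin and Vul [KV] proved it for piecewise smooth maps with one break, and Khmelev [Kh] for a class of maps with several breaks. Ghazouani [Gh] proved the last assertion of Corollary A(4) for $d=2$. Theorem 3 gives one criterion for all such translation families, and assumes nothing away from the singularity. Exceptional parameters do exist: Teplinsky [Te] found a piecewise affine map with four breaks on distinct orbits and an absolutely continuous invariant measure.

*Forced maps.* For Möbius maps, statements like Theorems 1, 2 and 4 form Kotani theory [K1, K2], which Avila and Krikorian [AK] extended to monotone $\mathrm{SL}(2,\mathbb R)$ cocycles. For nonlinear maps there are results for independent or hyperbolic forcing [Cr, AV, M]. For quasiperiodic forcing there are results near rotations [KWYZ] and in strongly contracting regimes [J].

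To my knowledge, Theorems 1–5 are new in the generality stated. We do not claim smoothness of the conjugacy. For general monotone families we do not prove that $p$ is positive.

*Borrowed ideas.* Lemma 2.2 is due to Duarte, Gorodetski and Kleptsyn [DGK]. The averaging in Section 2 is modelled on Kaufman's proof of the projection theorem [Ka] and its conical version [CT]. Section 4 extends Arnold's gluing construction as presented in [BG]. Theorem 4 follows the strategy of [K2]. Section 8 uses the spectral averaging of [Al, SW].

## 2. An energy identity

This section treats both kinds of families. In a monotone $C^1$ family, call an invariant measure $m$ *admissible* if $\frac1n\log\partial_tF^n_{\omega,x}(t)\to0$ for $m$-almost every $(x,t)$. In an Arnold family, call it *admissible* if it is diffuse. If a family is of both kinds, either convention may be used.

We may assume that $X$ is a compact metric space and that $T$ and $x\mapsto F_{\omega,x}$ are Borel. For a probability $m$ on $X\times\mathbb T$, put
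$$\mathcal E_\omega(m)=\sup_{g\in C(X\times\mathbb T)}\Big(2\int g\,dm-\mathbb E\int_0^1\frac{g^2}{v_{\omega,x}}\,dt\Big).$$
This equals $\mathbb E\int v_{\omega,x}p_x^2\,dt$ if $m$ has a density $p\in L^2$, and equals $+\infty$ otherwise. It is lower semicontinuous, convex in $m$, and strictly convex where it is finite.

**Proposition 2.1.** *For almost every $\omega$, every admissible measure $m$ satisfies $\mathcal E_\omega(m)=\rho'(\omega)<\infty$.*

In the next two lemmas, $m$ is invariant for $\Phi_\omega$ and $m'$ for $\Phi_{\omega'}$. The measure $m\otimes m'$ on $X\times\mathbb T^2$ with fibres $m_x\times m'_x$ is invariant under $(x,s,t)\mapsto(Tx,F_{\omega,x}s,F_{\omega',x}t)$. A tilde denotes the periodic lift of a measure to $\mathbb R$.

**Lemma 2.2** ([DGK])**.** *Let $\omega<\omega'$ and $g_x=F_{\omega',T^{-1}x}\circ F^{-1}_{\omega,T^{-1}x}$. Then*
$$\rho(\omega')-\rho(\omega)=\mathbb E\int\tilde m'_x\big([s,g_x(s))\big)\,dm_x(s).$$

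*Proof.* The function $N=\lfloor F_{\omega',x}t-F_{\omega,x}s\rfloor-\lfloor t-s\rfloor$ is well defined and bounded on $X\times\mathbb T^2$. Its Birkhoff sums telescope, so its integral against $m\otimes m'$ is $\rho(\omega')-\rho(\omega)$. Since $\lfloor t-s\rfloor=\lfloor F_{\omega',x}t-F_{\omega',x}s\rfloor$, the function $N$ counts the integer translates of $F_{\omega',x}t$ in $[F_{\omega,x}s,F_{\omega',x}s)$. Now use the invariance of $m$ and $m'$. ∎

**Lemma 2.3.** *If $m$ is admissible, then for every $K\geq1$,*
$$(m\otimes m')\{\operatorname{dist}(s,t)\le K|\omega'-\omega|\}\to0\qquad\text{as }\omega'\to\omega,$$
*uniformly in the choice of $m'$.*

*Proof.* For diffuse $m$ this follows from dominated convergence. So consider a monotone $C^1$ family, with $\partial_tF,\partial_\omega F\in[1/L,L]$.

Put $d=\omega'-\omega$, fix $n$, and let
$$M_n(x,s)=\max_{j\le n}|\log\partial_tF^j_{\omega,x}(s)|.$$
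Along the orbit $(s_j,t_j)$ of $(s,t)$, call $j\in\{1,\dots,n\}$ a *visit* if $\operatorname{dist}(s_j,t_j)\le K|d|$. We claim that, for $|d|$ small in terms of $n$ and $K$, there are at most $C(1+M_n)$ visits, where $C=C(K,L)$.

If there is a visit, we can lift the two orbits so that $|t_j-s_j|\le C_n|d|<1/2$ for all $0\le j\le n$. Then $y_j=(t_j-s_j)/d$ satisfies
$$y_{j+1}=a_jy_j+b_j,\qquad b_j\ge1/L,$$
where $a_j$ is a value of $\partial_tF_{\omega,T^jx}$ between $s_j$ and $t_j$. Put $P_j=a_0\cdots a_{j-1}$ and $B=e^{1+M_n}$. By equicontinuity, $1/B\le P_j\le B$ for small $|d|$.

The numbers $w_j=y_j/P_j$ increase, with $w_j-w_{j-1}\ge1/(LP_j)$. At a visit we have $|w_j|\le K/P_j$, so
$$|w_j|\le KB,\qquad w_j-w_{j-1}\ge L^{-1}\max\big(|w_j|/K,\,1/B\big).$$
Hence at most $2L+1$ visits have $|w_j|\le1/B$. At most $KL+1$ visits have $w_j$ in a given interval $\pm[2^i,2^{i+1}]$. Only $O(\log(KB^2))$ such intervals are needed, which proves the claim.

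By invariance, the limit superior in the lemma is at most $\frac Cn\int(1+M_n)\,dm$. This tends to $0$ as $n\to\infty$, by admissibility and bounded convergence. ∎

*Proof of Proposition 2.1.* Suppose the proposition fails. The pairs $(\omega,m)$ violating it form a Borel set, since disintegrations can be chosen jointly Borel in $(m,x)$. By the Jankov–von Neumann selection theorem, there are a set $D$ of positive measure and a measurable choice of admissible $m_\omega$, $\omega\in D$, with $\mathcal E_\omega(m_\omega)\ne\rho'(\omega)<\infty$.

By the theorems of Lusin and Egorov, we may assume that:

* $D$ is compact;
* $m_\omega$, $\rho'(\omega)$ and $\mathcal E_\omega(m_\omega)\in[0,\infty]$ are continuous on $D$;
* the difference quotients of $\rho$ converge to $\rho'$ uniformly on $D$.

After a translation, every neighbourhood of $0$ meets $D$ in positive measure. Let $\lambda$ be normalized Lebesgue measure on $D\cap[-\eta,\eta]$. Then
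$$q_\eta:=\iint\frac{\rho(\omega')-\rho(\omega)}{\omega'-\omega}\,d\lambda\,d\lambda\longrightarrow\rho'(0)\qquad(\eta\to0).$$

On the fibre over $x$, use the coordinate $u=\int_0^t ds/v_{0,x}(s)$. In this coordinate $\mathcal E_0$ is the expected squared $L^2(du)$ norm of the density. In particular it is invariant under translations in $u$.

For $\omega<\omega'$ in $D\cap[-\eta,\eta]$, put $d=\omega'-\omega$. Working in the coordinate $u$, define a measure on $\mathbb R$ by
$$Q_{\omega,\omega'}(B)=\mathbb E\int\tilde m_{\omega',x}(u+B)\,dm_{\omega,x}(u).$$
Fix $0<\delta<1/3$. For small $\eta$, the map $g_x$ of Lemma 2.2 increases $u$ by an amount strictly between $(1-\delta)d$ and $(1+\delta)d$. Therefore
$$Q_{\omega,\omega'}\big([0,(1-\delta)d]\big)\le\rho(\omega')-\rho(\omega)\le Q_{\omega,\omega'}\big([0,(1+\delta)d]\big).\tag{1}$$

Translate $m_\omega$ by $-s\omega$ in $u$, and let $\nu_s$ be the $\lambda$-average of these measures. For each $s$, $\nu_s\to m_0$ weakly as $\eta\to0$. Let $\nu_s^r$ be the convolution of $\nu_s$ in $u$ with $r^{-1}1_{[0,r]}$. By convexity and lower semicontinuity, $\mathcal E_0(\nu_s^r)\le\mathcal E_0(\nu_s)$, with convergence as $r\to0$.

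Put $k_r(y)=r^{-1}(1-|y|/r)_+$. Expanding the square gives
$$\int_a^b\mathcal E_0(\nu_s^r)\,ds=2\iint_{\omega<\omega'}\int W(y,d)\,dQ_{\omega,\omega'}(y)\,d\lambda\,d\lambda,\qquad W(y,d)=\int_a^bk_r(y-sd)\,ds.\tag{2}$$
The kernel satisfies $W\le\min(1/d,(b-a)/r)$. It vanishes for $y$ outside $[ad-r,bd+r]$, and it equals $1/d$ on $[ad+r,bd-r]$.

*Upper bound.* Take $a=\delta$ and $b=1-2\delta$. By (1), the pairs with $d\ge r/\delta$ contribute at most $q_\eta$ to (2). Writing $d=\sigma r$, the other pairs contribute at most
$$C_\eta\int d\lambda(\omega)\int_0^{1/\delta}1_D(\omega+\sigma r)\,Q_{\omega,\omega+\sigma r}\big([-2r/\delta,2r/\delta]\big)\,d\sigma .$$
This tends to $0$ with $r$, by Lemma 2.3 and bounded convergence. Fatou's lemma gives $\int_a^b\mathcal E_0(\nu_s)\,ds\le q_\eta$. Letting $\eta\to0$ and using lower semicontinuity, we get $(1-3\delta)\mathcal E_0(m_0)\le\rho'(0)$.

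*Lower bound.* Take $a=-\delta$ and $b=1+2\delta$. For $d\ge r/\delta$ we have $W=1/d$ on $[0,(1+\delta)d]$. Let $r\to0$ and use (1), (2) and convexity:
$$q_\eta\le\int_a^b\mathcal E_0(\nu_s)\,ds\le(1+3\delta)\int\mathcal E_0(m_\omega)\,d\lambda .$$
Since $v_\omega/v_0\to1$ uniformly as $\omega\to0$, the last integral tends to $\mathcal E_0(m_0)$ as $\eta\to0$.

Letting $\delta\to0$ in both bounds gives $\mathcal E_0(m_0)=\rho'(0)$, a contradiction. ∎

## 3. Proof of Theorem 1

We use two standard facts about an ergodic invariant measure $m$; compare [RW].

**(a)** *If $m$ is not diffuse, it is carried by an invariant family of finite sets.* Indeed, $m_x(\{t\})$ is an invariant function, hence a positive constant.

**(b)** *In a $C^1$ family, suppose $m$ has negative exponent. Then $m$-almost every point has a neighbourhood in its fibre whose forward images shrink exponentially, and $m$ is not diffuse.* The first claim follows by induction from the equicontinuity of $\log\partial_tF$. For the second, the shrinking intervals keep a fixed positive fibre mass. If $m$ were diffuse, $T^nx$ would return infinitely often to a set on which the distribution functions of the $m_x$ are equicontinuous, a contradiction.

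For a positive exponent, (b) holds with time reversed.

**Lemma 3.1.** *For almost every $\omega$, if an admissible measure exists, then (AC) holds.*

*Proof.* Take $\omega$ as in Proposition 2.1. The admissible measures form a convex set on which $\mathcal E_\omega$ is finite and constant. By strict convexity there is only one, say $m$. It is ergodic, because its normalized restriction to an invariant set is admissible.

Any other ergodic measure is not admissible. By (a) and (b), it is carried by finite invariant sets $P_x$. The $m_x$-measure of the arc from $t$ to the next point of $P_x$ is then an invariant function of $(x,t)$. It is not $m$-almost everywhere constant, because $m$ is diffuse. This contradicts the ergodicity of $m$. ∎

It remains to prove (MS) when no admissible measure exists. In that case every ergodic measure has nonzero exponent.

Choose an ergodic measure $m_*$, and take $Y=(X\times\mathbb T,m_*,\Phi_\omega)$ as a new base. For $y=(x,t)$ consider the homeomorphism of $[0,1]$ given by
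$$g_y(s)=F_{\omega,x}(t+s)-F_{\omega,x}(t).$$
An *invariant graph* is a measurable $\gamma:Y\to[0,1]$, taken modulo null sets, with $g_y(\gamma(y))=\gamma(\Phi_\omega y)$. The constants $0$ and $1$ are examples.

By ergodicity, distinct graphs are strictly ordered. By Poincaré recurrence, distinct graphs are almost surely not asymptotic in either direction of time. Each graph defines an ergodic measure through $y\mapsto(x,t+\gamma(y))$, so it has a nonzero exponent.

There are finitely many graphs. Otherwise a strictly monotone sequence of graphs would converge to a graph $\gamma$. By (b), one of them would be asymptotic to $\gamma$ with positive probability.

Let $\gamma<\gamma'$ be consecutive graphs, and suppose $\gamma$ has negative exponent. The supremum of the points forward asymptotic to $\gamma$ is an invariant graph in $(\gamma,\gamma']$, so it equals $\gamma'$. Then $\gamma'$ has positive exponent, since otherwise the two graphs would be asymptotic. The same argument applies with the order or the time reversed.

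Thus the signs of the exponents alternate. Every point between consecutive graphs is forward asymptotic to the attracting one and backward asymptotic to the repelling one. The convergence is exponential, by the equicontinuity of $\log\partial_tF$.

Let $A_x$ and $R_x$ consist of the points $t+\gamma(x,t)$ for the attracting and the repelling graphs, respectively. These sets do not depend on $t$. Indeed, $R_x$ is exactly the set of points with no neighbourhood whose forward images shrink to length zero, and $A_x$ is the analogous set in backward time. By Poincaré recurrence, all invariant measures are carried by $A_x\cup R_x$. This proves (MS), which clearly excludes (AC). ∎

## 4. The complex rotation number

We use the following classical results.

* **Ahlfors–Bers** [AB]. A Beltrami coefficient of sup norm less than $1$ has a unique quasiconformal solution fixing $0,1,\infty$. The solution depends holomorphically on holomorphic parameters. Normalized $K$-quasiconformal maps form a compact family.
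* **Koebe.** If $g$ is univalent on the disc of radius $r$ about $w$, then $|g''(w)/g'(w)|\le4/r$. Its image contains the disc of radius $r|g'(w)|/4$ about $g(w)$.
* **Privalov** [Zy, Ch. XIV]. If a holomorphic function on $\mathbb H$ is nontangentially bounded at each point of a set, it has finite nontangential limits almost everywhere on that set. If a holomorphic function has nontangential limit $0$ on a set of positive measure, it vanishes identically.
* **Beurling–Ahlfors** [BA]. An $M$-quasisymmetric element of $\mathcal H$ has a quasiconformal extension to a half-plane that commutes with the unit translation, and whose dilatation tends to $1$ as $M\to1$.

Let $\mathbf F=(F_n)_{n\in\mathbb Z}$ be a sequence of $L$-bi-Lipschitz elements of $\mathcal H$ with $F_n(0)$ bounded. Let $z=\omega+i\varepsilon\in\mathbb H$. Take copies $\Pi_n$ of the strip $\{0\le\operatorname{Im}w\le\varepsilon\}$, and glue the real point $t\in\Pi_n$ to $F_n(t)+z\in\Pi_{n+1}$. Parametrize the resulting surface by $\mathbb C$:
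$$\Theta\big(t+i(s-n)\big)=(1-s)t+s\big(F_{n-1}(t)+z\big)\in\Pi_n,\qquad0\le s\le1 .$$
The Beltrami coefficient $\beta=(\Theta_t+i\Theta_s)/(\Theta_t-i\Theta_s)$ is $1$-periodic and holomorphic in $z$. Its norm is less than $1$, locally uniformly in $z$ and uniformly over sequences with given bounds.

Let $\Psi$ be the normalized solution. It conjugates the unit translation to an affine map without fixed points that sends $0$ to $1$. So it commutes with the unit translation. Let $\varphi_{\mathbf F}$ be the restriction of $\Psi\circ\Theta^{-1}$ to $\Pi_0$. It is univalent in the interior and equals $\Psi$ on $\mathbb R$.

Let $H^-$ and $H^+$ be the normalized quasiconformal self-maps, with coefficient $\beta$, of the upper and the lower half-plane respectively. They too commute with the unit translation. The map $H^-$ depends only on the past $(F_n)_{n<0}$, and $H^+$ only on the future $(F_n)_{n\ge0}$. Apply Schwarz reflection to $H^-\circ\Theta^{-1}$ on $\Pi_0$ and to $H^+\circ\Theta^{-1}$ on $\Pi_1$. Koebe's estimate then gives, on $\mathbb R$,
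$$H^-=g^-,\qquad H^+=g^+\circ F_0,\qquad\text{with } g^\pm\in\mathcal H,\quad|(\log (g^\pm)')'|\le4/\varepsilon .\tag{3}$$

The maps $\Psi$ and $H^\pm$ depend continuously on $\mathbf F$ in the product topology. Indeed, if $\mathbf F_j\to\mathbf F$ with uniform bounds, any limit of the normalized solutions becomes conformal in each strip after composition with $\Theta^{-1}$. It is therefore the solution for $\mathbf F$.

Now consider a uniformly bi-Lipschitz Arnold family. Write $\Psi_x$, $\varphi_x$, $H_x^\pm$ for the maps attached to $(F_{T^nx})_n$. Uniqueness gives $\Psi_{Tx}(\zeta)=\Psi_x(\zeta-i)+c_x$, where $c_x=-\Psi_x(-i)$. Hence
$$\varphi_{Tx}(F_x(t)+z)=\varphi_x(t)+c_x .\tag{4}$$
The **complex rotation number** is the holomorphic function $\tau(z)=\mathbb E\,c_x(z)$.

From now on, $\iint$ denotes integration over $t+iy\in[0,1]+i[0,\varepsilon]$. Put $a_x=\iint|\varphi_x'|^2$. Since $\varphi_x'$ has mean $1$ on horizontal lines, $a_x\ge\varepsilon$.

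The images of $\Pi_1,\dots,\Pi_n$ fill the region between $\Psi_x(\mathbb R)$ and $\Psi_{T^nx}(\mathbb R)-\sum_{j<n}c_{T^jx}$. Modulo $\mathbb Z$, this region has area $\operatorname{Im}\sum_{j<n}c_{T^jx}+O(1)$. Taking expectations and letting $n\to\infty$, we obtain
$$\mathbb E\,a_x=\operatorname{Im}\tau(z).\tag{5}$$

Next define
$$\Gamma(z)=\mathbb E\int_0^1\log|\varphi_x'(u+z/2)|\,du .$$
For real $u$, the preimage of $u+z/2\in\Pi_0$ under $\Theta$ does not depend on $z$. So $\varphi_x(u+z/2)$ is holomorphic in $z$, and so is its nonvanishing derivative in $u$. Thus $\Gamma$ is harmonic.

The horizontal mean of a periodic harmonic function is affine in the height. Therefore
$$\Gamma(z)=\frac1\varepsilon\,\mathbb E\iint\log|\varphi_x'|,\qquad-\frac8\varepsilon\le\Gamma(z)\le\frac12\log\frac{\operatorname{Im}\tau(z)}{\varepsilon}.\tag{6}$$
The lower bound is Koebe's estimate on the midline, where $\max|\varphi_x'|\ge1$. The upper bound follows from Jensen's inequality and (5).

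## 5. Proof of Theorem 2

Consider any Arnold family for which $Z$ has positive measure. By Lemma 3.1, (AC) holds on a subset $Z_0\subset Z$ of full measure. For $\omega\in Z_0$, let $p$ be the density, so that $\|p\|^2=\rho'(\omega)\geq1$.

Let $F^k_x$ be the piecewise affine interpolation of $F_x$ at the points of $\frac1k\mathbb Z$. For fixed $k$ these maps are uniformly bi-Lipschitz, so Section 4 gives $\varphi^k_x$, $a^k_x$, $\tau_k$ and $\Gamma_k$.

Let $p^k_x$ be obtained by averaging $p_x$ over the intervals of this partition. Let $q^k_{Tx}$ be obtained by averaging $p_{Tx}$ over their images under $F_x+\omega$. Then $F^k_x+\omega$ sends $p^k_x\,dt$ to $q^k_{Tx}\,dt$, and $p^k,q^k\to p$ in $L^2$.

If the $F_x$ are already uniformly bi-Lipschitz, we instead take $F^k=F$ and $p^k=q^k=p$ throughout.

**Lemma 5.1.** *After passing to a subsequence, $\tau_k\to\tau$ and $\Gamma_k\to\Gamma$ locally uniformly on $\mathbb H$. For almost every $\omega\in Z_0$, with $z=\omega+i\varepsilon$,*
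$$|\tau(z)-\rho(\omega)|\le\varepsilon\rho'(\omega),\qquad\lim_{\varepsilon\to0}\frac{\operatorname{Im}\tau(z)}\varepsilon=\rho'(\omega),\tag{7}$$
$$\lim_{\varepsilon\to0}\,\lim_{k\to\infty}\mathbb E\,e_x=0,\qquad\text{where } e_x=\frac1\varepsilon\iint|(\varphi_x^k)'(t+iy)-p_x(t)|^2 .\tag{8}$$

*Proof.* Put $\psi_x=\varphi^k_x-\mathrm{id}$. Integrating (4) against $p^k_x\,dt\,d\mu$ gives
$$\tau_k(z)=\mathbb E\int_0^1\Big[(F_x^k(t)+z-t)\,p^k_x(t)+\psi_x(t+i\varepsilon)\,q^k_x(t)-\psi_x(t)\,p_x^k(t)\Big]dt .$$
By Fourier expansion, on either boundary line $\psi_x$ differs from its mean by at most $C_\varepsilon(a^k_x)^{1/2}$ in $L^2(dt)$. The functions $p^k_x-p_x$ and $q^k_x-p_x$ have mean zero. Replacing $p^k$ and $q^k$ by $p$, we get, as $k\to\infty$,
$$\tau_k(z)-\rho(\omega)=i\,\mathbb E\iint(\varphi^k_x)'\,p_x+o(1)\big(1+\sqrt{\operatorname{Im}\tau_k(z)}\big).\tag{9}$$

By (5), the integral has modulus at most $(\varepsilon\rho'(\omega)\operatorname{Im}\tau_k(z))^{1/2}$. So $\tau_k(z)$ is bounded. Normality, together with (6), now gives a subsequence along which $\tau_k$ and $\Gamma_k$ converge on all of $\mathbb H$.

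In the limit $|\tau(z)-\rho(\omega)|^2\le\varepsilon\rho'(\omega)\operatorname{Im}\tau(z)$. This gives the first part of (7) for every $\omega\in Z_0$. Taking imaginary parts in (9) and using (5), we also find
$$\lim_{k\to\infty}\mathbb E\,e_x=\rho'(\omega)-\operatorname{Im}\tau(z)/\varepsilon .\tag{10}$$

For $\omega,\omega'\in Z_0$, apply the Schwarz–Pick lemma at $\omega+i\varepsilon$ and $\omega'+i\varepsilon$, and let $\varepsilon\to0$:
$$\Big(\frac{\rho(\omega')-\rho(\omega)}{\omega'-\omega}\Big)^2\le\rho'(\omega')\,\liminf_{\varepsilon\to0}\frac{\operatorname{Im}\tau(\omega+i\varepsilon)}\varepsilon .$$
By Lusin's theorem, for almost every $\omega\in Z_0$ we may let $\omega'\to\omega$ in $Z_0$ with $\rho'(\omega')\to\rho'(\omega)$. This proves the second part of (7), and (10) then gives (8). ∎

We now finish the proof of Theorem 2. By (6), (7) and Harnack's inequality, $\Gamma$ is nontangentially bounded above at almost every point of $Z_0$. Let $\Gamma^*$ be a harmonic conjugate. Both parts of Privalov's theorem, applied to $e^{\Gamma+i\Gamma^*}$, show that $\Gamma(\omega+i0)$ exists and is finite for almost every $\omega\in Z_0$.

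For $\eta>0$ we have
$$\log|(\varphi^k_x)'|\le\log(\eta+p_x)+\eta^{-1}|(\varphi^k_x)'-p_x| .$$
Integrate this, and use (6) and (8) as $k\to\infty$ and then $\varepsilon\to0$. We obtain
$$\mathbb E\int_0^1\log(\eta+p_x)\,dt\ge\Gamma(\omega+i0)>-\infty .$$
Letting $\eta\to0$ gives $\log p\in L^1$. So $p>0$ almost everywhere, and $h_x$ and its inverse are absolutely continuous. The conjugated maps preserve Lebesgue measure, so they are translations. ∎

## 6. The past and the future nearly agree

We keep the notation of Section 5. Call a random quantity *negligible* if it tends to $0$ in probability when first $k\to\infty$ and then $\varepsilon\to0$.

**Lemma 6.1.** *For almost every $\omega\in Z$, the quantity $\sup_{t\in\mathbb R}|\varphi^k_x(t)-h_x(t)|$ at $z=\omega+i\varepsilon$ is negligible.*

*Proof.* Choose a line $\operatorname{Im}w=y$ inside $\Pi_0$ on which $\int_0^1|(\varphi^k_x)'-p_x|\,dt\le\sqrt{e_x}$. Choose a similar line inside $\Pi_1$, for $Tx$.

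For real $t$, join the two lines by the vertical segments through $t\in\Pi_0$ and $F^k_x(t)+z\in\Pi_1$. Let $\ell(t)$ be the length of the image of this arc under $\Psi\circ\Theta^{-1}$. By the Cauchy–Schwarz inequality,
$$\int_0^1\ell\,p^k_x\,dt\le b_x:=\sqrt{\varepsilon a^k_x}\,\|p_x\|_{L^2}+\sqrt{\varepsilon a^k_{Tx}}\,\|p_{Tx}\|_{L^2}.$$
The quantity $b_x$ is negligible, by (5) and (7).

Fix $0<\delta<1/4$. For any $t$ there are $t_-<t<t_+$ with $\int_{t_-}^{t_+}p^k_x\le2\delta$ and $\ell(t_\pm)\le b_x/\delta$. The two arcs through $t_\pm$ and the two lines bound a closed quadrilateral containing $t$ and $t+iy$. Its image has perimeter at most
$$4\delta+2b_x/\delta+\sqrt{e_x}+\sqrt{e_{Tx}}+\|p^k_x-p_x\|_{L^1}+\|q^k_{Tx}-p_{Tx}\|_{L^1}.$$
This bounds $|\varphi^k_x(t)-\varphi^k_x(t+iy)|$, uniformly in $t$. Also
$$|\varphi^k_x(t+iy)-\varphi^k_x(iy)-h_x(t)|\le\sqrt{e_x},\qquad \varphi^k_x(0)=0 .$$
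Since $\delta$ is arbitrary, the lemma follows. ∎

We normalize the modulus of a ring domain so that $\{0<\operatorname{Im}w<M\}/\mathbb Z$ has modulus $M$.

**Lemma 6.2.** *Let $R\subset\mathbb C$ be a ring domain of finite modulus, and let $\Psi_z$ be the maps of Section 4 for a fixed sequence. Then $z\mapsto\operatorname{mod}\Psi_z(R)$ is superharmonic.*

*Proof.* The function is continuous, by quasi-invariance of moduli. Fix $z_0$, and identify $\Psi_{z_0}(R)$ conformally with $\{0<\operatorname{Im}w<M\}/\mathbb Z$. Transport the Beltrami coefficient of $\Psi_z\circ\Psi_{z_0}^{-1}$ to this annulus, and extend it with period $iM$.

The solution defines a torus $\mathbb C/(\mathbb Z+\theta(z)\mathbb Z)$, with $\theta$ holomorphic and $\theta(z_0)=iM$. This torus contains a conformal copy of $\Psi_z(R)$ in the homotopy class of $1$. The length–area inequality gives $\operatorname{mod}\Psi_z(R)\le\operatorname{Im}\theta(z)$, with equality at $z_0$.

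So at every point our function is touched from above by a harmonic majorant. It therefore satisfies the super-mean-value inequality. ∎

Let $\Lambda(\kappa)$ be the modulus (the reciprocal of the extremal length) of the family of curves in $\mathbb H$ joining $[-1,0]$ to $[\kappa,\infty)$. This is a decreasing homeomorphism of $(0,\infty)$ with $\Lambda(1)=1$. For a triple $\mathbf t=(t_1<t_2<t_3)$ and $H,\tilde H\in\mathcal H$, put
$$\Lambda_H=\Lambda\Big(\frac{H(t_3)-H(t_2)}{H(t_2)-H(t_1)}\Big),\qquad\Delta_{\mathbf t}(H,\tilde H)=\frac{2\sqrt{\Lambda_H\Lambda_{\tilde H}}}{\Lambda_H+\Lambda_{\tilde H}}\in(0,1].$$
Thus $\Delta_{\mathbf t}$ is close to $1$ exactly when $\Lambda_H/\Lambda_{\tilde H}$ is.

Let $\varpi(z)$ be the harmonic measure of $Z$ in $\mathbb H$ seen from $z$. By Fatou's theorem, $\varpi\to1$ nontangentially at almost every point of $Z$.

**Proposition 6.3.** *For every $z\in\mathbb H$ and every triple $\mathbf t$, for almost every $x$,*
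$$\limsup_{k\to\infty}\Delta_{\mathbf t}\big(H^{k,-}_{x,z},H^{k,+}_{x,z}\big)\ge\varpi(z).\tag{11}$$

*Proof.* Let $M_1$ and $M_2$ be the moduli of the images under $\Psi^k_{x,z}$ of the rings
$$\mathbb C\setminus\big([t_1,t_2]\cup[t_3,\infty)\big),\qquad\mathbb C\setminus\big((-\infty,t_1]\cup[t_2,t_3]\big).$$
Put
$$U^k_x(z)=2\sqrt{M_1M_2}=\inf_{s>0}\,(sM_1+M_2/s).$$
By Lemma 6.2, this is a positive superharmonic function of $z$.

The curves joining the two boundary components of either ring include those in the image of the upper half-plane and those in the image of the lower one. These two subfamilies lie in disjoint domains. Hence
$$\frac1{M_1}\ge\Lambda_{H^-}+\Lambda_{H^+},\qquad\frac1{M_2}\ge\frac1{\Lambda_{H^-}}+\frac1{\Lambda_{H^+}}.$$
Multiplying, we get $U^k_x\le\Delta_{\mathbf t}(H^-,H^+)\le1$.

The two image rings are determined by $\varphi^k_x|_{\mathbb R}$. If we replace this map by the homeomorphism $h_x$ of Theorem 2, the rings become symmetric about $\mathbb R$. Their moduli are then $1/(2\Lambda_{h_x})$ and $\Lambda_{h_x}/2$, with product $1/4$.

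The moduli are lower semicontinuous under uniform convergence of the boundary maps, as one sees by exhausting a ring by relatively compact subrings. By Lemma 6.1, $1-U^k_x(\omega+i\varepsilon)$ is therefore negligible for almost every $\omega\in Z$.

Now fix $z$, and let $P$ be the Poisson kernel. For $0<\varepsilon<\operatorname{Im}z$, superharmonicity gives
$$U^k_x(z)\ge\int_ZU^k_x(\omega+i\varepsilon)\,P_{z-i\varepsilon}(\omega)\,d\omega .$$
Integrate over a measurable set $B\subset X$, and apply Fatou's lemma as $k\to\infty$ and then $\varepsilon\to0$. Since $U^k_x\le1$, we obtain
$$\int_B\limsup_kU^k_x(z)\,d\mu\ge\liminf_k\int_BU^k_x(z)\,d\mu\ge\mu(B)\,\varpi(z).$$
As $B$ is arbitrary, (11) follows. ∎

## 7. Symmetry and determinism

**Proof of Theorem 3.** For almost every $x$, (11) holds for all rational triples and all $z$ in a countable dense set. Suppose that such an $F_x$ is not symmetric. Then there are rational triples $(t_n-s_n,t_n,t_n+s_n)$ with $s_n\to0$ and
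$$\frac{F_x(t_n+s_n)-F_x(t_n)}{F_x(t_n)-F_x(t_n-s_n)}\longrightarrow\kappa\in[0,\infty]\setminus\{1\}.$$

Fix $z$ in the dense set. By (3), the maps $g^\pm$ change ratios of lengths inside an interval of length $l$ by a factor of at most $e^{4l/\operatorname{Im}z}$, independently of $k$. Also $F^k_x\to F_x$ uniformly. Applying (11) to the $n$-th triple and letting $n\to\infty$ gives
$$\varpi(z)\le\frac{2\sqrt{\Lambda(\kappa)}}{1+\Lambda(\kappa)}<1,$$
where the middle term means $0$ if $\kappa\in\{0,\infty\}$. This contradicts $\sup\varpi=1$. ∎

**Proof of Corollary A.** The invariant measure of a map with irrational rotation number has no atoms, so $I(f)\subset Z$. Part (1) is then Theorem 2.

The first assertion of (2) is Theorem 3. A break clearly violates symmetry. If $F$ is symmetric, then $(F(c+2s)-F(c))/(F(c+s)-F(c))\to2$ as $s\to0$. Hence $F(c+2^{-n})-F(c)=2^{-n+o(n)}$, which excludes $F(c+s)-F(c)=O(|s|^{1+\alpha})$.

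Part (3) follows from (2) and Herman's theorem [H1], quoted in §1.3.

For (4), almost every $f+\omega$ has periodic points, by (2). A break is periodic for only countably many $\omega$, because the lifted iterates are strictly increasing in $\omega$. For the other parameters, the return map is affine near each periodic point. If a multiplier were $1$, the interior of the fixed set of the return map would be nonempty, open and closed. The breaks would then be periodic. So all periodic orbits are hyperbolic.

Finally, parametrize the maps with $d$ breaks by the breaks and their images. Fubini's theorem, applied in the direction that translates all the images, gives the last assertion. ∎

**Proof of Theorem 4.** Here $F^k=F$. By continuity in $\mathbf F$ and (11),
$$\Delta_{\mathbf t}(H^-_{\mathbf F,z},H^+_{\mathbf F,z})\ge\varpi(z)$$
for *all* $\mathbf F\in\Omega$, all $z$ and all $\mathbf t$.

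Let $\mathbf F,\mathbf G\in\Omega$ have the same past, so that $H^-_{\mathbf F}=H^-_{\mathbf G}$. As $\varpi(z)\to1$, the ratio $\Lambda_{H^+_{\mathbf G}}/\Lambda_{H^+_{\mathbf F}}$ tends to $1$ uniformly in $\mathbf t$. So the quasisymmetry constant of $H^+_{\mathbf G}\circ(H^+_{\mathbf F})^{-1}$ on $\mathbb R$ tends to $1$. Let $V$ be its Beurling–Ahlfors extension to the lower half-plane.

Let $\chi_{\mathbf F}$ be the normalized quasiconformal map of $\mathbb C$ with coefficient $\beta$ in the lower half-plane and $0$ in $\mathbb H$. Define $\chi_{\mathbf G}$ likewise. Both depend holomorphically on $z$. Define
$$g=\begin{cases}\chi_{\mathbf G}\circ\chi_{\mathbf F}^{-1}&\text{on }\chi_{\mathbf F}(\overline{\mathbb H}),\\[2pt] \chi_{\mathbf G}\circ(H^+_{\mathbf G})^{-1}\circ V\circ H^+_{\mathbf F}\circ\chi_{\mathbf F}^{-1}&\text{elsewhere.}\end{cases}$$
The two formulas agree on the quasicircle $\chi_{\mathbf F}(\mathbb R)$. So $g$ is quasiconformal, has the dilatation of $V$, and commutes with the unit translation.

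Fix $w\in\mathbb H$. The map $\zeta\mapsto g(\zeta+\chi_{\mathbf F}(w))-\chi_{\mathbf G}(w)$ fixes $0,1,\infty$, so it tends to the identity as $\varpi(z)\to1$. It is conformal on a disc about $0$ whose radius does not depend on $z$. This follows from Koebe's estimates, because $\chi'_{\mathbf F}$ has mean $1$ on horizontal lines. Its derivative at $0$ therefore tends to $1$:
$$\chi'_{\mathbf G}(w)/\chi'_{\mathbf F}(w)\to1\qquad\text{as }\varpi(z)\to1 .$$

This ratio is holomorphic in $z$ and has nontangential limit $1$ almost everywhere on $Z$. By Privalov's theorem it is identically $1$. Hence $\chi_{\mathbf F}=\chi_{\mathbf G}$ on $\overline{\mathbb H}$, for every $z$.

Now $H^+_{\mathbf F}\circ\chi_{\mathbf F}^{-1}$ and $H^+_{\mathbf G}\circ\chi_{\mathbf G}^{-1}$ are normalized Riemann maps of the same domain. So $H^+_{\mathbf F}=H^+_{\mathbf G}$ on $\mathbb R$. Letting $\operatorname{Im}z\to\infty$ in (3) gives $F_0-F_0(0)=G_0-G_0(0)$. ∎

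**Proof of Corollary B.** By Theorem 1, it suffices to show that $Z$ is null. Suppose not. By Theorem 4 and the compactness of $\Omega$, the map $F_0-F_0(0)$ is a continuous function of the past on $\Omega$. This is impossible in case (1).

In case (2), compactness gives an $N$ such that $F_{-N},\dots,F_{-1}$ determine $F_0$. Along a sequence in $\Omega$, the blocks of length $N$ then form a bi-infinite orbit of a map on a finite set. Such an orbit is periodic, a contradiction. ∎

## 8. Proof of Theorem 5

*The inequality.* Integrating (4) against any invariant measure $m$ of $\Phi_\omega$ gives
$$\tau(z)-\rho(\omega)=\int D\,dm,\qquad D(x,t)=\varphi_x(t+i\varepsilon)-\varphi_x(t).$$
Send $u+iy$ to $F_{T^{-1}x}^{-1}(u-\omega)+i(y-\varepsilon)\in\Pi_{-1}$ when $y\ge\varepsilon$, and to $F_x(u)+\omega+i(y+\varepsilon)\in\Pi_1$ when $y\le0$. Composing with $\Psi_x\circ\Theta^{-1}$ extends $\varphi_x$ to an $L$-quasiconformal map of the strip $\{-\varepsilon<\operatorname{Im}w<2\varepsilon\}$.

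Consider the circles about $t+i\varepsilon/2$ with radii between $\varepsilon/2$ and $3\varepsilon/2$. Their images have length at least $|D|$, and form a family of modulus at least $\log3/(2\pi L)\ge1/(6L)$. For $\varepsilon\le1/3$ they cover an area of at most $a_{T^{-1}x}+a_x+a_{Tx}$. Hence
$$|D|^2\le6L\,(a_{T^{-1}x}+a_x+a_{Tx}),$$
and (5) gives the inequality.

*Parameters in $Z$.* For almost every $\omega\in Z$, the stated expansion follows from (7).

*The converse.* Let $Y$ be the set of $\omega$ where $\tau(\omega+i0)$ exists and is real. By the inequality, $\tau(\omega+i0)=\rho(\omega)$ on $Y$. Let $N\subset Y$ be the subset where $\operatorname{Im}\tau(\omega+i\varepsilon)/\varepsilon$ is unbounded as $\varepsilon\to0$. We first show that $N$ is null.

For real $\alpha$, the Herglotz representation gives positive measures $\sigma_\alpha$ with
$$\operatorname{Im}\frac1{\alpha-\tau(z)}=\frac{\operatorname{Im}\tau(z)}{|\alpha-\tau(z)|^2}=\int\frac{\operatorname{Im}z}{|s-z|^2}\,d\sigma_\alpha(s).$$
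There is no linear term, because $\operatorname{Im}\tau(z)\ge\operatorname{Im}z$. The integral of the left side over $\alpha$ is $\pi$. So $\int\sigma_\alpha\,d\alpha$ is Lebesgue measure.

A positive measure gives no mass to the set where its Poisson integral has vertical limit $0$. Hence $\sigma_\alpha(Y\setminus\rho^{-1}(\alpha))=0$. Since $\rho$ is monotone, $\rho^{-1}(\alpha)$ has at most one point for all but countably many $\alpha$.

If $\sigma_\alpha(\{\omega\})=c>0$, the displayed formula gives $\operatorname{Im}\tau(\omega+i\varepsilon)\le\varepsilon/c$, so $\omega\notin N$. Thus $\sigma_\alpha(N)=0$ for almost every $\alpha$, and $N$ is null.

Now let $\omega\in Y\setminus N$, and put
$$G_\varepsilon(x,t)=\frac1\varepsilon\int_0^\varepsilon\varphi_x(t+iy)\,dy,\qquad q_\varepsilon=\partial_tG_\varepsilon .$$
By (5), $\|q_\varepsilon\|^2\le\operatorname{Im}\tau/\varepsilon$, which is bounded. Let $q$ be a weak limit point as $\varepsilon\to0$. Then $\int_0^1q_x\,dt=1$ for almost every $x$.

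The function $G_\varepsilon$ differs from each of $\varphi_x(t)$ and $\varphi_x(t+i\varepsilon)$ by at most $(\varepsilon\operatorname{Im}\tau)^{1/2}$ in $L^2$. By (4) and the bi-Lipschitz bound,
$$G_\varepsilon(Tx,F_x(t)+\omega)-G_\varepsilon(x,t)-c_x\longrightarrow0\quad\text{in }L^2 .$$
Differentiating in $t$ in the sense of distributions gives $F_x'\cdot(q\circ\Phi_\omega)=q$. So $|q|$, once normalized, is an invariant density, and $\omega\in Z$. ∎
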